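\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[margin=1.2in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem*{con}{Conventions}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Aut}{Aut}
\newcommand\PP{\mathbb{P}}
\newcommand\ZZ{\mathbb{Z}}
\newcommand\QQ{\mathbb{Q}}
\newcommand\RR{\mathbb{R}}
\newcommand\CC{\mathbb{C}}
\newcommand\FF{\mathbb{F}}
\newcommand\OO{\mathcal{O}}
\newcommand\HH{\mathfrak{H}}
\newcommand\EE{\mathcal{E}}
\newcommand\Qbar{\overline{\QQ}}

\title[Uniform Shafarevich bounds for Petri general curves]{Uniform bounds for integral points on the moduli of Petri general curves}
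\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{11G30 (11G10, 11D61, 14H40, 14H42, 14K25)}
\keywords{Shafarevich conjecture, effectivity, uniformity, theta constants, Schottky form, Prym varieties, unit equations}

\begin{document}

\begin{abstract}
We bound the Faltings height of a curve of genus at most five with Petri general reduction outside a finite set of places, effectively and uniformly over all number fields. To reach genus five, we prove the same bound for abelian fourfolds with smooth theta divisor. In every genus, we show that the number of such curves is at most polynomial in the discriminant of the field and the norm of the bad places, with an exponent depending only on the genus.
\end{abstract}

\maketitle
\thispagestyle{empty}

\section{Introduction}
We prove quantitative forms of the Shafarevich conjecture for Petri general curves, with constants that are independent of the number field.

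Let $K$ be a number field and let $S$ be a finite set of finite places of $K$. By Faltings's theorem \cite{Faltings}, there are only finitely many smooth proper curves of a given genus $g\geq2$ over $\OO_{K,S}$. His proof does not bound their heights. Bounds were later found for hyperelliptic and cyclic curves \cite{dJR,Kanel}, and for abelian varieties of $\GL_2$-type over certain totally real fields \cite{Alpoge,KK}. In \cite{Javanpeykar} Javanpeykar used del Pezzo surfaces to treat a dense open substack of $\mathcal M_3$, namely the stack of smooth plane quartics.

In December 2026, Alp\"oge and OpenAI announced effective forms of Vojta's conjecture for points of bounded degree; see \cite{OpenAI} and the account in \cite[\S1]{Mello}, on which our description is based. These would settle the effective Shafarevich conjecture over number fields of bounded degree. One may still ask, as Moret-Bailly did for the Mordell conjecture \cite{MB}, for bounds that hold over all number fields at once. This is the question we study. We use neither these announcements nor Faltings's theorem.

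A smooth proper curve $C$ over an algebraically closed field is \emph{Petri general} if, for every line bundle $M$ on $C$, the multiplication map
\[ \mathrm H^0(C,M)\otimes \mathrm H^0(C,\omega_C\otimes M^{-1})\longrightarrow \mathrm H^0(C,\omega_C)\]
is injective. Such curves form a dense open substack of $\mathcal M_g$ for every $g$ \cite{Gieseker}. In genus three they are the smooth plane quartics, and in genus four they are the smooth curves of bidegree $(3,3)$ in $\PP^1\times\PP^1$. We call a smooth proper curve over a scheme Petri general if its geometric fibres are.

Write $d_K$ for the degree of $K$, $D_K$ for the absolute value of its discriminant, $N_S$ for the product of the norms of the places in $S$, and $h_F$ for the stable Faltings height.

\begin{theorem}\label{thm:curves}
There is an effectively computable absolute constant $c$ with the following property. For every number field $K$, every finite set $S$ of finite places of $K$, and every Petri general curve $C$ over $\OO_{K,S}$ of genus $3$, $4$ or $5$,
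\[ h_F(\mathrm{Jac}(C_K))\leq (2D_KN_S)^{c\log(3d_K)}.\]
\end{theorem}

In genus three this is a sharper form of the main result of \cite{Javanpeykar}, where the height bound is exponential in a power of $D_KN_S$. We are not aware of an earlier treatment of genus four or five by linear forms in logarithms. We reach genus five through Prym varieties and the following result on abelian varieties which are not Jacobians.

\begin{theorem}\label{thm:fourfolds}
There is an effectively computable absolute constant $c$ with the following property. For every $K$ and $S$, and every principally polarized abelian scheme $A$ over $\OO_{K,S}$ of relative dimension four whose geometric fibres have smooth theta divisors,
\[ h_F(A_K)\leq (2D_KN_S)^{c\log(3d_K)}.\]
\end{theorem}

In arbitrary genus we bound the number of curves. The second part of the next theorem is an analogue of Evertse's bound for the unit equation \cite{Evertse}: it depends neither on the discriminant of $K$ nor on the size of the primes in $S$.

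\begin{theorem}\label{thm:count_intro}
For every $g\geq3$ there is a real number $c(g)$ such that, for every $K$ and $S$, the following statements hold.
\begin{enumerate}
\item There are at most $(2D_KN_S)^{c(g)}$ isomorphism classes of Petri general curves of genus $g$ over $\OO_{K,S}$.
\item At most $c(g)^{d_K+\lvert S\rvert}$ of them have a Jacobian whose $8$-torsion is $K$-rational.
\end{enumerate}
\end{theorem}

The same bounds hold for abelian schemes of any dimension with no vanishing theta null (Theorem \ref{thm:count}).

The proofs start from the fact that, for all the objects above, the ratios of the even theta constants are $S$-units away from $2$. This places a finite cover of the moduli space in a torus, where the theorem of Evertse--Schlickewei--Schmidt \cite{ESS} applies. Effectivity requires linear relations with only three terms. In dimension four, Schottky's modular form splits into four linear factors on a Kummer cover. On a Jacobian one factor vanishes. If the theta divisor is smooth, then all four factors are units, and they differ in pairs by $2$. In both cases we obtain a unit equation, and the double transitivity of the symplectic group on even characteristics shows that its conjugates control all theta constants.

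Searching for units on an \'etale cover is a standard strategy; see Bilu \cite{Bilu} and, in higher dimension, Levin \cite{Levin}. Theta constants were used to bound integral points on Siegel modular varieties, under restrictions on the number of places, by Le Fourn \cite{LeFourn} and Box--Le Fourn \cite{BLF}. The theta identities we use are classical.

We fall short of a uniform effective Shafarevich theorem for all curves. Our height bounds stop at genus five, and all our results require general reduction outside $S$. Moreover, for fields of a fixed degree, the announced results would give height bounds linear in $\log(D_KN_S)$, which are much stronger than ours. What the present paper adds to them is the uniformity in the degree, with proofs resting only on published results.

\begin{con}
Number fields are subfields of $\Qbar\subset\CC$, and $h$ is the absolute logarithmic Weil height. Ramification refers to finite places only. If $L/K$ is a finite extension, then $S_L$ is the set of places of $L$ above $S$. Curves have geometrically connected fibres. Isomorphisms and models of polarized abelian varieties respect the polarizations. In Sections \ref{sec:theta}--\ref{sec:curves}, the symbols $c$, $c(g)$ and $c(n)$ denote effectively computable positive numbers, depending only on the indicated parameter, which may change from line to line.
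\end{con}

\section{Theta constants}\label{sec:theta}

Let $g\geq2$ and let $\HH_g$ be the Siegel upper half space. For $\tau$ in $\HH_g$, let $A_\tau$ be the associated principally polarized abelian variety. Let $\EE_g$ be the set of pairs $m=(m',m'')$ in $\{0,1\}^g\times\{0,1\}^g$ with $m'\cdot m''$ even, and put $e_g=\lvert\EE_g\rvert$. For $m$ in $\EE_g$, define
\[ \theta_m(\tau)=\sum_{x\in\ZZ^g+m'/2}\exp\left(\pi i\, x\cdot\tau x+\pi i\, x\cdot m''\right).\]
These functions have no common zero, and we write $\theta(\tau)=(\theta_m(\tau))_m\in\PP^{e_g-1}(\CC)$.

A principally polarized abelian variety over an algebraically closed field of characteristic different from two \emph{has a vanishing theta null} if one of its symmetric theta divisors has positive even multiplicity at the origin. Its theta divisor is then singular. The variety $A_\tau$ has a vanishing theta null if and only if $\theta_m(\tau)=0$ for some $m$ in $\EE_g$.

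We recall two facts from \cite[Ch.~V]{Igusa}.
\begin{enumerate}
\item[(T1)] The group $\Sp_{2g}(\ZZ)$ acts on $\EE_g$ through $\Sp_{2g}(\FF_2)$. This action is doubly transitive. For every $\gamma$ and $\tau$ there is a $j\in\CC^\times$ such that, for all $m$, we have $\theta_{\gamma m}(\gamma\tau)=\zeta j\,\theta_m(\tau)$ for some eighth root of unity $\zeta$.
\item[(T2)] The products $\theta_m\theta_n$ are modular forms of weight one for Igusa's group $\Gamma(4,8)$, which is torsion-free and contains $\Gamma(8)$. The map $\theta:\Gamma(4,8)\backslash\HH_g\to\PP^{e_g-1}(\CC)$ is injective.
\end{enumerate}

Let $\mathcal A_{g,8}$ be the moduli scheme over $\ZZ[1/2,\zeta_8]$ of principally polarized abelian schemes with symplectic level $8$ structure, and let $\omega$ be its Hodge line bundle. This scheme is smooth with geometrically irreducible fibres, and its complex points form $\Gamma(8)\backslash\HH_g$ \cite[Ch.~IV]{FC}. By the $q$-expansion principle \cite[Ch.~V, \S1]{FC}, a modular form of weight $k$ for $\Gamma(8)$ with integer Fourier coefficients defines a section of $\omega^{\otimes k}$. This section is non-zero on each fibre of characteristic $p$, unless $p$ divides all the coefficients.

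Let $Z_{\mathrm{sing}}\subset\mathcal A_{g,8}$ be the locus where the theta divisor is singular, and let $Z_{\mathrm{null}}$ be the locus where there is a vanishing theta null. Both are closed. Indeed, the symmetric theta divisors form proper flat families over a finite \'etale cover of $\mathcal A_{g,8}$, and the parity of the multiplicity at the origin is locally constant because $2$ is invertible.

\begin{lemma}\label{lem:generate}
Let $f$ be a modular form of weight $k$ for $\Gamma(8)$ with integer Fourier coefficients, and let $p$ be an odd prime which does not divide all of them. Let $Z\subset\mathcal A_{g,8}$ be a closed subset containing the complex zeros of $f$. Let $\OO$ be a local ring of residue characteristic $p$, and let $x\in\mathcal A_{g,8}(\OO)$ map the closed point outside $Z$. Then $x^*f$ generates $x^*\omega^{\otimes k}$.
\end{lemma}
\begin{proof}
The zero scheme of $f$ is a divisor. It contains no fibre of characteristic $p$, and these fibres are irreducible. Therefore each of its points of characteristic $p$ is a specialization of one of its points of characteristic zero, and so lies in $Z$.
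\end{proof}

\begin{lemma}\label{lem:theta_units}
Let $\tau\in\HH_g$.
\begin{enumerate}
\item If $A_\tau$ has a model over a number field $L$ whose $8$-torsion is $L$-rational, then $\theta(\tau)\in\PP^{e_g-1}(L)$.
\item Let $\OO$ be a valuation ring of $\Qbar$ of odd residue characteristic. Suppose that $A_\tau$ has a model over $\OO$ which is an abelian scheme, and that the special fibre has no vanishing theta null. Then the $\theta_m(\tau)$ are non-zero and their ratios lie in $\OO^\times$.
\end{enumerate}
\end{lemma}
\begin{proof}
The standard level $8$ structure on $A_\tau$ is defined over $L$ in $(1)$, and it extends over $\OO$ in $(2)$. Thus $\tau$ defines a point of $\mathcal A_{g,8}(L)$, respectively of $\mathcal A_{g,8}(\OO)$. The non-zero Fourier coefficients of $\theta_m$ lie in $\{\pm1,\pm2\}$. In particular, the $\theta_m\theta_n$ are sections of $\omega$ on $\mathcal A_{g,8}$, which proves $(1)$. Formal Fourier series over $\FF_p$ form an integral domain, so $\theta_m^2$ is non-zero modulo every odd prime $p$. By Lemma \ref{lem:generate} with $Z=Z_{\mathrm{null}}$, every $\theta_m^2$ generates the pull-back of $\omega$ to $\OO$. This proves $(2)$.
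\end{proof}

The next lemma shows that one ratio of products of theta constants, together with its conjugates, controls the whole point $\theta(\tau)$.

\begin{lemma}\label{lem:average}
Let $P$ and $Q$ be disjoint subsets of $\EE_g$ of the same cardinality $k\geq1$, and put $u=\prod_{m\in P}\theta_m/\prod_{m\in Q}\theta_m$. Let $\tau\in\HH_g$ be such that the $\theta_m(\tau)$ are non-zero and have algebraic ratios. If $h(u(\gamma\tau))\leq H$ for all $\gamma$ in $\Sp_{2g}(\ZZ)$, then $h(\theta(\tau))\leq e_gH$.
\end{lemma}
\begin{proof}
Let $G=\Sp_{2g}(\FF_2)$, and let $V\subset\RR^{\EE_g}$ be the space of vectors with coordinate sum zero. Since $G$ is doubly transitive on $\EE_g$, the representation $V$ is absolutely irreducible. Put $w=\mathbf 1_P-\mathbf 1_Q$, so that $w\in V$ and $\langle w,w\rangle=2k$. By Schur's lemma and a comparison of traces, every $x$ in $V$ satisfies
\begin{equation}\label{eq:schur}
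 x=\frac{e_g-1}{2k\lvert G\rvert}\sum_{\sigma\in G}\langle x,\sigma w\rangle\,\sigma w.
\end{equation}
Put $z_m=\theta_m(\tau)/\theta_0(\tau)$ and $u_\sigma=\prod_{m\in\sigma P}z_m/\prod_{m\in\sigma Q}z_m$. By (T1), we have $h(u_\sigma)\leq H$ for all $\sigma$. Let $v$ be a place of a number field containing the $z_m$. We apply \eqref{eq:schur} to the orthogonal projection of $(\log\lvert z_m\rvert_v)_m$ to $V$, and obtain
\[ \max_m\log\lvert z_m\rvert_v-\frac1{e_g}\sum_m\log\lvert z_m\rvert_v\leq\frac{e_g-1}{2k\lvert G\rvert}\sum_{\sigma\in G}\bigl\lvert\log\lvert u_\sigma\rvert_v\bigr\rvert.\]
Now sum over $v$ with the usual weights. By the product formula, the left side becomes $h(\theta(\tau))$, and $\lvert\log\lvert u_\sigma\rvert_v\rvert$ sums to $2h(u_\sigma)$.
\end{proof}

\begin{lemma}[Bost--David, Pazuki]\label{lem:pazuki}
If $A_\tau$ is defined over $\Qbar$, then
\[ h_F(A_\tau)\leq c(g)\bigl(1+h(\theta(\tau))\bigr).\]
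\end{lemma}
\begin{proof}
Let $h_\Theta$ be the theta height of level $r=2$, which differs from $h(\theta(\tau))$ by at most $c(g)$. Put $h_\Theta^+=\max(1,h_\Theta)$ and $h_F^+=\max(1,h_F)$. By \cite[Cor.~1.3]{Pazuki}, we have $\lvert h_\Theta^+-h_F^+/2\rvert\leq c(g)\log(h_\Theta^++2)$.
\end{proof}

\section{The unit equation}

For a number field $K$ and a finite set $S$ of finite places of $K$, define
\[ \Delta(K,S)=2D_KN_S,\qquad B(K,S)=\Delta(K,S)^{\log(3d_K)}.\]
Note that $B(K,S)\geq\Delta(K,S)\geq2$. Minkowski's discriminant bound gives $2^{d_K}\leq2D_K$, so that
\begin{equation}\label{eq:minkowski}
 2^{d_K+\lvert S\rvert}\leq\Delta(K,S).
\end{equation}

\begin{lemma}\label{lem:extension}
Let $n$ be a positive integer. Let $S'$ be the union of $S$ and a set of places dividing $n$, and let $L/K$ be an extension of degree at most $n$ which is unramified outside $S'$. Then
\[ \Delta(L,S'_L)\leq\Delta(K,S)^{c(n)},\qquad B(L,S'_L)\leq B(K,S)^{c(n)}.\]
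\end{lemma}
\begin{proof}
We have $N_{S'}\leq n^{d_K}N_S$ and $N_{S'_L}\leq N_{S'}^n$. At a place $w$ of $L$ with ramification index $e$ over $K$, the exponent of the different is at most $e-1+\mathrm{ord}_w(e)$ \cite[Ch.~III, \S6]{SerreLF}. Hence the exponent of the relative discriminant at a place $v$ in $S'$ is at most $n(1+\mathrm{ord}_v(n!))$. It follows that
\[ D_L\leq D_K^nN_{S'}^n(n!)^{nd_K}.\]
The first inequality now follows from \eqref{eq:minkowski}. It implies the second, as $d_L\leq nd_K$.
\end{proof}

The next lemma is the theorem of Gy\H{o}ry--Yu, with the dependence on $K$ and $S$ put in the form we need.

\begin{lemma}[Gy\H{o}ry--Yu]\label{lem:units}
Suppose that $S$ is non-empty. If $x$ and $1-x$ lie in $\OO_{K,S}^\times$, then $h(x)\leq B(K,S)^c$.
\end{lemma}
\begin{proof}
Write $d=d_K$, $t=\lvert S\rvert$, $s=d+t$ and $\log^*=\max(1,\log)$. Let $R_S$ be the $S$-regulator, and let $N_{\max}$ be the largest norm of a place in $S$. The explicit bound in \cite[Thm.~1]{GY} implies that
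\[ h(x)\leq(2ds)^{cs}N_{\max}R_S(1+\log^*R_S).\]
The standard estimates for the $S$-regulator and for the product of the class number and the regulator \cite[Ch.~1]{EG} give
\[ R_S\leq D_K^{1/2}(\log^*D_K)^{d-1}\prod_{v\in S}\log N_v\leq3d^dD_K^{3/2}N_S.\]
As $N_{\max}\leq N_S$, it suffices to show that $(ds)^s\leq B(K,S)^c$.

By \eqref{eq:minkowski}, we have $(3d)^s\leq B(K,S)^c$. At most $d$ places lie above a given prime number. Thus the $j$-th smallest norm of a place in $S$ is at least $j/d$, and $N_S\geq t!/d^t$. Therefore
\[ s^s\leq(2d)^{2d}(2t)^{2t}\leq(2d)^{2d}(6d)^{2t}N_S^2\leq B(K,S)^c.\qedhere\]
\end{proof}

\section{An effective Shafarevich theorem for abelian fourfolds}

We use the following theorem of Schottky and Igusa \cite{IgusaSchottky,IgusaIrr}; see also \cite{Freitag}. There are pairwise disjoint subsets $P_1,P_2,P_3$ of $\EE_4$, each with eight elements, and choices of sign $r_i=\pm\prod_{m\in P_i}\theta_m$, such that
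\[ J=r_1^2+r_2^2+r_3^2-2r_1r_2-2r_1r_3-2r_2r_3\]
is a non-zero modular form of weight $8$ for $\Sp_8(\ZZ)$ whose zero locus is the closure of the locus of Jacobians.

The Fourier coefficients of $J$ are integers. We fix a non-zero one, and let $n_0$ be twice its absolute value. This is an absolute constant, which can be computed by expanding the series.

\begin{lemma}\label{lem:schottky_unit}
Let $\OO$ be a valuation ring of $\Qbar$ whose residue characteristic is a prime not dividing $n_0$, and let $\tau\in\HH_4$. Suppose that $A_\tau$ has a model over $\OO$ which is an abelian scheme, and that the special fibre has a smooth theta divisor. Then the $\theta_m(\tau)$ are non-zero, and the numbers $\theta_m(\tau)/\theta_0(\tau)$ and $J(\tau)/\theta_0(\tau)^{16}$ lie in $\OO^\times$.
\end{lemma}
\begin{proof}
The special fibre has no vanishing theta null. By Lemma \ref{lem:theta_units} and its proof, the ratios $\theta_m/\theta_0$ are units and $\theta_0^{16}$ generates the pull-back of $\omega^{\otimes8}$. Every curve of genus four has a pencil of degree three, so the theta divisor of its Jacobian is singular. Hence the closed set $Z_{\mathrm{sing}}$ contains the complex zeros of $J$. By Lemma \ref{lem:generate}, the form $J$ also generates the pull-back of $\omega^{\otimes8}$.
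\end{proof}

We state the main estimate in terms of theta constants only. This will allow us to apply it to Prym varieties without studying their fields of definition.

\begin{proposition}\label{prop:main}
Let $L$ be a number field containing $\zeta_8$, and let $T$ be a finite set of finite places of $L$ containing those above $2$. Let $\tau\in\HH_4$ satisfy the following conditions.
\begin{enumerate}
\item The $\theta_m(\tau)$ are non-zero, and $(\theta_m(\tau)/\theta_0(\tau))^2\in\OO_{L,T}^\times$ for all $m$ in $\EE_4$.
\item The number $J(\tau)/\theta_0(\tau)^{16}$ is either zero or a unit in the integral closure of $\OO_{L,T}$ in $\Qbar$.
\end{enumerate}
Then $h(\theta(\tau))\leq B(L,T)^c$.
\end{proposition}
\begin{proof}
By (T1) and the modularity of $J$, both conditions are preserved when $\tau$ is replaced by $\gamma\tau$ with $\gamma$ in $\Sp_8(\ZZ)$. By Lemma \ref{lem:average}, it therefore suffices to show that they imply $h(r_1(\tau)/r_3(\tau))\leq B(L,T)^c$.

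Choose $a$ and $b$ in $\Qbar$ such that $a^2=r_1(\tau)/r_3(\tau)$ and $b^2=r_2(\tau)/r_3(\tau)$. By $(1)$, the numbers $a^4$ and $b^4$ lie in $\OO_{L,T}^\times$. Hence $M=L(a,b)$ has degree at most $16$ over $L$ and is unramified outside $T$, and $a$ and $b$ are units of $R=\OO_{M,T_M}$. Lemma \ref{lem:extension} gives $B(M,T_M)\leq B(L,T)^c$. The definition of $J$ yields
\begin{equation}\label{eq:factor}
 \frac{J(\tau)}{r_3(\tau)^2}=(1+a+b)(1-a-b)(1+a-b)(1-a+b).
\end{equation}

Suppose first that $J(\tau)=0$. Then $\pm a\pm b=1$ for some choice of signs, and Lemma \ref{lem:units} gives $h(a)\leq B(L,T)^c$.

Suppose next that $J(\tau)\neq0$. By $(1)$ and $(2)$, the left side of \eqref{eq:factor} is a unit of $R$. The four factors on the right lie in $R$, so each of them is a unit. Put
\[ x=\frac{1+a+b}2,\qquad y=\frac{1+a-b}2.\]
Since $2$ is invertible in $R$, the numbers $x$, $1-x$, $y$ and $1-y$ are units of $R$. As $a=x+y-1$, Lemma \ref{lem:units} gives
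\[ h(a)\leq h(x)+h(y)+\log3\leq B(L,T)^c.\]
In both cases $h(r_1(\tau)/r_3(\tau))=2h(a)\leq B(L,T)^c$, as required.
\end{proof}

We fix some notation for the proofs of Theorems \ref{thm:curves} and \ref{thm:fourfolds}. Let $A$ be a principally polarized abelian scheme over $\OO_{K,S}$ of relative dimension $g\leq5$. Let $S'$ be the union of $S$ and the places dividing $n_0$, and put
\begin{equation}\label{eq:LT}
 L=K(A[8]),\qquad T=S'_L.
\end{equation}
The field $L$ contains $\zeta_8$, by the Weil pairing. It has degree at most $\lvert\GL_{10}(\ZZ/8)\rvert$ over $K$, and it is unramified outside $S'$. By Lemma \ref{lem:extension},
\begin{equation}\label{eq:BLT}
 B(L,T)\leq B(K,S)^c.
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:fourfolds}]
Let $L$ and $T$ be as in \eqref{eq:LT}, and choose $\tau$ with $A_\CC\cong A_\tau$. By Lemma \ref{lem:theta_units}, the point $\theta(\tau)$ is defined over $L$. We apply Lemma \ref{lem:schottky_unit} at every finite place of $\Qbar$ not above $T$, and find that both conditions of Proposition \ref{prop:main} hold. The theorem now follows from \eqref{eq:BLT} and Lemma \ref{lem:pazuki}.
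\end{proof}

\section{An effective Shafarevich theorem for Petri general curves}\label{sec:curves}

We first translate the Petri condition into statements about theta divisors.

\begin{lemma}\label{lem:petri}
Let $C$ be a Petri general curve of genus $g\geq3$ over an algebraically closed field of characteristic different from two.
\begin{enumerate}
\item The Jacobian of $C$ has no vanishing theta null.
\item If $g=5$, then the Prym variety of every connected \'etale double cover of $C$ has a smooth theta divisor.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\kappa$ be a theta characteristic on $C$. If $s$ and $t$ were independent sections of $\kappa$, then $s\otimes t-t\otimes s$ would be a non-zero element of the kernel of the Petri map. Hence $h^0(\kappa)\leq1$. The symmetric theta divisors on the Jacobian are the divisors $W_{g-1}-\kappa$, and their multiplicities at the origin are the numbers $h^0(\kappa)$, by the Riemann--Kempf singularity theorem. This proves $(1)$.

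Suppose that $g=5$ and that the theta divisor of a Prym variety of $C$ is singular. By Mumford's theorem \cite[\S7]{Mumford} (see also \cite[Thm.~4.10]{Beauville}), which holds in every characteristic other than two, the curve $C$ is hyperelliptic, trigonal or bielliptic, or it has a theta characteristic with $h^0\geq2$. We have just excluded the last case. If $M$ has degree at most three and $h^0(M)\geq2$, then $h^0(\omega_C\otimes M^{-1})\geq3$, and the Petri map cannot be injective since $2\cdot3>5$. Finally, let $f:C\to E$ be a double cover of an elliptic curve. Then $\omega_C=f^*N$ for a line bundle $N$ of degree four on $E$. The pull-back of a square root of $N$ is a theta characteristic with $h^0\geq2$, which is again impossible.
\end{proof}

We need two more classical identities. The first is Riemann's relation in dimension three \cite{RF}:
\begin{equation}\label{eq:riemann}
 \prod_{i,j\in\{0,1\}}\theta_{(000,\,ij0)}=\prod_{i,j\in\{0,1\}}\theta_{(001,\,ij0)}+\prod_{i,j\in\{0,1\}}\theta_{(000,\,ij1)}.
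\end{equation}
The second is the Schottky--Jung relation, proved by Farkas and Rauch \cite{FR}. Let $\tau\in\HH_5$ be any period matrix of a complex curve of genus five. Then this curve has a connected \'etale double cover whose Prym variety has a period matrix $\pi\in\HH_4$ such that, for some $\lambda$ in $\CC^\times$,
\begin{equation}\label{eq:SJ}
 \theta_{(m',m'')}(\pi)^2=\lambda\,\theta_{(0m',\,0m'')}(\tau)\,\theta_{(0m',\,1m'')}(\tau)\qquad\text{for all }(m',m'')\in\EE_4.
\end{equation}
Here $0m'$ denotes the vector $m'$ preceded by the entry $0$, and similarly for $0m''$ and $1m''$.

\begin{proof}[Proof of Theorem \ref{thm:curves}]
Let $A$ be the Jacobian of $C$ over $\OO_{K,S}$, and let $L$ and $T$ be as in \eqref{eq:LT}. The period matrices of $C_\CC$ form one orbit under $\Sp_{2g}(\ZZ)$. By Lemmas \ref{lem:petri} and \ref{lem:theta_units}, every period matrix $\tau$ satisfies
\begin{equation}\label{eq:units}
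 \theta_m(\tau)/\theta_0(\tau)\in\OO_{L,T}^\times\qquad\text{for all }m\in\EE_g.
\end{equation}
By \eqref{eq:BLT} and Lemma \ref{lem:pazuki}, it suffices to prove that $h(\theta(\tau))\leq B(L,T)^c$.

Suppose that $g=3$. Let $u$ be the quotient of the first product on the right of \eqref{eq:riemann} by the product on the left. For every period matrix $\tau$, the numbers $u(\tau)$ and $1-u(\tau)$ lie in $\OO_{L,T}^\times$. The required bound follows from Lemmas \ref{lem:units} and \ref{lem:average}.

Suppose that $g=4$. Then $J(\tau)=0$, and Proposition \ref{prop:main} applies.

Finally, suppose that $g=5$. Let $\tau$ be any period matrix, and let $\pi$ be as in \eqref{eq:SJ}. By \eqref{eq:SJ} and \eqref{eq:units}, the point $\pi$ satisfies condition $(1)$ of Proposition \ref{prop:main}. We claim that it satisfies condition $(2)$.

Let $\OO$ be the valuation ring of a finite place of $\Qbar$ not above $T$. The double cover in \eqref{eq:SJ} is given by a point of order two on $A_{\Qbar}$. As $A[2]$ is finite \'etale over $\OO$, this point extends to a section with non-zero reduction. Since $C(\OO)$ is non-empty and $\OO$ is local, this section is the class of a line bundle $\eta$ on $C_\OO$ whose square is trivial. The line bundle $\eta$ defines an \'etale double cover of $C_\OO$ with geometrically connected fibres. As $2$ is invertible in $\OO$, the Prym construction gives a principally polarized abelian scheme over $\OO$ whose fibres are the Prym varieties of the fibres \cite[\S6]{Beauville}. This is a model of $A_\pi$, and its special fibre has a smooth theta divisor by Lemma \ref{lem:petri}. Lemma \ref{lem:schottky_unit} now shows that $J(\pi)/\theta_0(\pi)^{16}\in\OO^\times$, which proves the claim.

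By Proposition \ref{prop:main}, we have $h(\theta(\pi))\leq B(L,T)^c$. Fix distinct elements $m$ and $n$ of $\EE_4$, and define
\[ u=\frac{\theta_{(0m',\,0m'')}\,\theta_{(0m',\,1m'')}}{\theta_{(0n',\,0n'')}\,\theta_{(0n',\,1n'')}}.\]
By \eqref{eq:SJ}, we have $u(\tau)=(\theta_m(\pi)/\theta_n(\pi))^2$, so that $h(u(\tau))\leq2h(\theta(\pi))\leq B(L,T)^c$. This holds for every period matrix $\tau$ of $C_\CC$. Lemma \ref{lem:average} concludes the proof.
\end{proof}

\begin{remark}
The proofs bound both the degree and the height of $\theta(\tau)$. Thus the theta null points in Theorems \ref{thm:curves} and \ref{thm:fourfolds}, which determine the objects over $\Qbar$, lie in a finite set that can be written down from $K$ and $S$.
\end{remark}

\begin{remark}
There are two obstacles to going further. In higher genus we know of no suitable three-term relations between units. Moreover, the hypothesis on the fibres cannot simply be dropped from our argument. Indeed, $\mathcal M_g$ contains complete curves for $g\geq3$, and a complete curve has no non-constant units, even after passing to a finite cover.
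\end{remark}

\section{A uniform Shafarevich theorem in every genus}

For counting, relations with any number of terms suffice. We use the following theorem of Evertse--Schlickewei--Schmidt \cite[Thm.~1.1]{ESS}. Let $a_1,\ldots,a_k$ be non-zero complex numbers, and let $\Lambda\subset(\CC^\times)^k$ be a subgroup of finite rank $\rho$. Then the equation $a_1x_1+\dots+a_kx_k=1$ has at most
\begin{equation}\label{eq:ESS}
 \exp\left((6k)^{3k}(\rho+1)\right)
\end{equation}
solutions in $\Lambda$ for which no non-empty subsum of the left side vanishes. In this section $c(g)$ denotes a positive number depending only on $g$.

Let $Y_g\subset\Gamma(4,8)\backslash\HH_g$ be the open subvariety on which no $\theta_m$ vanishes. Let $X_g$ be its image in the torus $(\CC^\times)^{e_g-1}$ under the morphism $(\theta_m/\theta_0)_{m\neq0}$.

\begin{lemma}\label{lem:closed}
The set $X_g$ is Zariski closed in $(\CC^\times)^{e_g-1}$, and every holomorphic map $\CC\to X_g$ is constant.
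\end{lemma}
\begin{proof}
Put $\mu(\tau)=\max_b\lvert\theta_{(0,b)}(\tau)\rvert$, where $b$ runs through $\FF_2^g$. The duplication formula
\[ \theta_{(0,a)}(2\tau)^2=2^{-g}\sum_{b\in\FF_2^g}\theta_{(0,b)}(\tau)\,\theta_{(0,a+b)}(\tau)\]
shows that $\mu(2\tau)\leq\mu(\tau)$. As $\mu(2^k\tau)$ tends to $1$, we have $\mu(\tau)\geq1$ for all $\tau$.

We claim that $Y_g\to(\CC^\times)^{e_g-1}$ is proper for the complex topology. Let $(\tau_k)$ be a sequence along which all ratios $\lvert\theta_m/\theta_n\rvert$ are bounded. As $\Gamma(4,8)$ has finite index, it suffices to find a subsequence which converges modulo $\Sp_{2g}(\ZZ)$. By (T1), we may assume that the $\tau_k$ lie in Siegel's fundamental domain. On this domain the diagonal entries of $\mathrm{Im}(\tau)$ satisfy $\sqrt3/2\leq y_1\leq\dots\leq y_g$, and $\mathrm{Im}(\tau)\geq c(g)^{-1}\mathrm{diag}(y_1,\ldots,y_g)$. Moreover, a subset on which $y_g$ is bounded is relatively compact \cite[Ch.~V, \S4]{Igusa}. Suppose that $y_g$ tends to infinity along a subsequence. Then $\theta_m(\tau_k)$ tends to zero for $m=(0\ldots01,\,0)$. Since the ratios are bounded, all theta constants tend to zero. This contradicts $\mu\geq1$ and proves the claim.

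Thus $X_g$ is closed in the complex topology. It is also constructible, and hence Zariski closed. By (T2) and properness, the map $Y_g\to X_g$ is a homeomorphism. Therefore a holomorphic map $\CC\to X_g$ lifts to a continuous map $\CC\to Y_g$ with analytic graph. This lift is holomorphic outside a discrete set, and hence everywhere. As $\Gamma(4,8)$ acts freely on $\HH_g$, it lifts further to $\HH_g$, which is isomorphic to a bounded domain. It is constant by Liouville's theorem.
\end{proof}

The proof of the next proposition is Laurent's reduction of subvarieties of tori to linear equations \cite{Laurent}.

\begin{proposition}\label{prop:count}
If $U\subset\CC^\times$ is a subgroup of finite rank $r$, then
\[ \lvert X_g\cap U^{e_g-1}\rvert\leq c(g)^{r+1}.\]
\end{proposition}
\begin{proof}
By Lemma \ref{lem:closed}, we may fix non-zero Laurent polynomials $f_1,\ldots,f_l$ defining $X_g$. They depend only on $g$. For $z$ in $X_g\cap U^{e_g-1}$, partition the terms of each sum $f_i(z)=0$ into minimal vanishing subsums. There are at most $c(g)$ systems of partitions, so it suffices to count the points $z$ giving a fixed system.

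Let $\sum_{\nu\in I}a_\nu z^\nu$ be one of the subsums, and choose $\nu_I$ in $I$. Then
\[ \sum_{\nu\in I\setminus\{\nu_I\}}-\frac{a_\nu}{a_{\nu_I}}\,z^{\nu-\nu_I}=1,\]
and no non-empty subsum vanishes, by minimality. By \eqref{eq:ESS}, there are at most $c(g)^{r+1}$ possibilities for the collection of all the numbers $z^{\nu-\nu_I}$, as $I$ and $\nu$ vary.

This collection determines the coset $zH$, where $H$ is the common kernel of the characters $\nu-\nu_I$. Multiplying $z$ by an element of $H$ multiplies each subsum by a scalar, so that $zH\subset X_g$. If $H$ had positive dimension, then it would contain a non-trivial one-parameter subgroup, contrary to Lemma \ref{lem:closed}. Thus $H$ is finite. It depends only on the system of partitions, so its order is at most $c(g)$.
\end{proof}

To remove the level structure, we need a version of Hermite's theorem which is uniform in the base field. The usual proof gives this.

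\begin{lemma}\label{lem:fields}
Let $n$ be a positive integer. The number of totally complex extensions $L/K$ in $\Qbar$ of degree at most $n$ which are unramified outside $S$ is at most $\Delta(K,S)^{c(n)}$.
\end{lemma}
\begin{proof}
By Lemma \ref{lem:extension}, there is a number $E\leq\Delta(K,S)^{c(n)}$ such that $2D_L^{1/2}\leq E$ for all these fields $L$. Let $\sigma_1,\ldots,\sigma_r$ represent the complex places of $L$. Consider the convex subset of $\CC^r$ given by
\[ \lvert\mathrm{Re}(x_1)\rvert<1/2,\qquad\lvert\mathrm{Im}(x_1)\rvert<E,\qquad\lvert x_j\rvert<1\quad(j\geq2).\]
Its volume is $2E\pi^{r-1}>2^rD_L^{1/2}$. By Minkowski's theorem, it contains the image of a non-zero $\alpha$ in $\OO_L$. The norm of $\alpha$ is a non-zero integer, so $\lvert\sigma_1(\alpha)\rvert\geq1$. Hence $\sigma_1(\alpha)$ is not real, and it differs from the image of $\alpha$ under every other embedding. Therefore $L=\QQ(\alpha)$.

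Let $v$ be the place of $K$ below $\sigma_1$. The coefficients of the minimal polynomial of $\alpha$ over $K$ lie in $\OO_K$. They have absolute value at most $2^n(E+1)^2$ at $v$, and at most $2^n$ at the other archimedean places. A cube of side $1/2$ in $K\otimes\RR\cong\RR^{d_K}$ contains at most one element of $\OO_K$, since the difference of two such elements has norm less than one in absolute value. Thus, once $v$ is fixed, each coefficient takes at most $2^{(n+3)d_K}(E+1)^4$ values. There are at most $d_K$ choices for $v$ and $n$ choices for the degree, and each polynomial gives at most $n$ fields. The lemma follows from \eqref{eq:minkowski}.
\end{proof}

\begin{theorem}\label{thm:count}
Let $g\geq2$. Let $\Sigma_g(K,S)$ be the set of isomorphism classes of principally polarized abelian schemes of relative dimension $g$ over $\OO_{K,S}$ such that no geometric fibre of characteristic different from two has a vanishing theta null. Then the following statements hold.
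\begin{enumerate}
\item We have $\lvert\Sigma_g(K,S)\rvert\leq(2D_KN_S)^{c(g)}$.
\item At most $c(g)^{d_K+\lvert S\rvert}$ elements of $\Sigma_g(K,S)$ have $K$-rational $8$-torsion.
\end{enumerate}
\end{theorem}
\begin{proof}
An abelian scheme over $\OO_{K,S}$ is the N\'eron model of its generic fibre, so we may count generic fibres.

We first prove $(2)$. Let $U$ be the group of elements of $K^\times$ which are units outside $S$ and the places above $2$. Its rank is at most $2d_K+\lvert S\rvert$. Let $A$ be as in $(2)$, and choose $\tau$ with $A_\CC\cong A_\tau$. By Lemma \ref{lem:theta_units}, the point $\tau$ maps to $X_g\cap U^{e_g-1}$. By (T2), its image determines the class of $\tau$ in $\Gamma(8)\backslash\HH_g$ up to $[\Gamma(4,8):\Gamma(8)]$ possibilities. This class is a $K$-point of the fine moduli scheme $\mathcal A_{g,8}$, so it determines $A_K$. Thus $(2)$ follows from Proposition \ref{prop:count}.

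To prove $(1)$, we may assume that $S$ contains the places above $2$, by Lemma \ref{lem:extension}. Put $n=\lvert\GL_{2g}(\ZZ/8)\rvert$. For $A$ in $\Sigma_g(K,S)$, the field $L=K(A[8])$ is Galois over $K$ of degree at most $n$, unramified outside $S$, and totally complex. By Lemma \ref{lem:fields}, there are at most $\Delta(K,S)^{c(g)}$ possibilities for $L$. Fix one of them. By $(2)$, \eqref{eq:minkowski} and Lemma \ref{lem:extension}, the number of possibilities for $A_L$ is at most
\[ c(g)^{d_L+\lvert S_L\rvert}\leq\Delta(L,S_L)^{c(g)}\leq\Delta(K,S)^{c(g)}.\]
The models of $A_L$ over $K$ are classified by $\mathrm H^1(\Gal(L/K),\Aut(A_L))$. The automorphism group of a polarized abelian variety acts faithfully on its $8$-torsion, so this set has at most $n^n$ elements. This proves $(1)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:count_intro}]
By Lemma \ref{lem:petri}, the Jacobian of a Petri general curve $C$ of genus $g$ over $\OO_{K,S}$ lies in $\Sigma_g(K,S)$. By Torelli's theorem over $K$ \cite{SerreTorelli}, the polarized Jacobian determines $C_K$ up to $K$-isomorphism. The curve $C_K$ in turn determines $C$, which is its minimal regular model. The result therefore follows from Theorem \ref{thm:count}.
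\end{proof}

\end{document}
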